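# Discontinuous phase transition in a short-range spin-glass model without time-reversal symmetry

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the nearest-neighbor model with $M$ Ising spins per site and $p$-spin interactions. Simulations of the case $M=2$, $p=3$, $D=4$ led Parisi, Picco and Ritort to conclude that the mean-field glass transition becomes continuous in finite dimensions. We prove that, for Gaussian couplings, the discontinuous transition survives for every odd $p\ge3$ and every $D\ge3$ once $M$ exceeds a finite value. At a temperature close to the mean-field one, the overlap distribution acquires a second peak at a finite distance from the first. Below this temperature the spin-glass susceptibility is proportional to the volume, self-averaging fails and the Gibbs state is not unique. There is no latent heat.

## I. Introduction

In mean-field $p$-spin glasses the configurational entropy vanishes at a positive temperature. The overlap jumps there, while the energy stays continuous. Kirkpatrick, Thirumalai and Wolynes [1] proposed this as a realization of the Adam–Gibbs–DiMarzio (AGM) scenario for the ideal glass transition. A basic question is whether such a transition can occur with short-range forces.

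A standard test is the $M$–$p$ model [2,3], which reduces to the Ising $p$-spin glass as $M\to\infty$. Parisi, Picco and Ritort [3] simulated $M=2$, $p=3$, $D=4$. They found evidence for a continuous transition with replica symmetry breaking, and attributed its continuity to short-range effects.

A replica calculation later showed that $M=2$ is already continuous in mean-field theory [4], which moved the question to larger $M$. Field-theoretic and droplet arguments have been given that the discontinuous transition is then destroyed in finite dimensions [5], or is at least very fragile [6]. Recent simulations of a one-dimensional proxy do not find it [7].

Analytic control of replica symmetry breaking on a lattice has been obtained when the range, the dimension or the number of components is sent to infinity [8]. Overlap fluctuations have also been proved for chains with power-law couplings [9]. These results do not decide the nearest-neighbor problem at fixed $M$ and $D$.

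Here we decide it for large fixed $M$. The difficulty is that mean-field theory makes a small error per site, which for a large droplet exceeds any surface tension. We cancel the volume terms exactly by entropy inequalities, and use mean-field estimates only near the surface of the droplet. The remaining fluctuations are treated by the coarse-graining developed for the random-field Ising model [10].

Section II contains the model and the result, and Section III the tools. Section IV deals with the energy and the entropy. Section V carries out the cancellation of volume terms. Section VI proves the gap in the overlap distribution, and Section VII gives the weight of the second peak and its consequences. We close with a discussion.

## II. The model and the result

Let $\Lambda=(\mathbb Z/L\mathbb Z)^D$, with $L$ a power of two and $V=L^D$. Each site carries $\sigma_x\in\{\pm1\}^M$. The Hamiltonian is

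$$\mathcal H=-\sum_eX_e(\sigma),\qquad X_e(\sigma)=M^{1/2}\binom{2M}{p}^{-1/2}\sum_IJ_{e,I}\,\sigma_I .$$

Here $e$ runs over the links, $I$ runs over the sets of $p$ spins among the $2M$ spins of $e$, and $\sigma_I$ is their product. The $J_{e,I}$ are independent standard Gaussians. For $M=2$, $p=3$ these are the interactions simulated in [3], where the couplings were $\pm1$.

We write $G$ for the Gibbs measure, and $\mathbb P$ for the joint law of the couplings and of independent replicas $\sigma,\sigma'$. The overlaps are

$$R_x=\frac{\sigma_x\cdot\sigma'_x}{M},\qquad R_e=\frac{R_x+R_y}2\quad(e=xy),\qquad q=\frac1V\sum_xR_x .$$

The covariance of $X_e$ is $MQ_e$, where $Q_e$ is a function of $R_e$ equal to $R_e^p+O(1/M)$.

With $z$ a standard Gaussian, put

$$\xi(r)=r^p,\quad\theta(r)=(p-1)r^p,\quad\Psi(\lambda)=\mathbb E\log\cosh(\lambda+\sqrt\lambda z)-\tfrac\lambda2,\quad\psi=2\Psi',$$

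$$\varphi_\beta(r)=\Psi\big(D\beta^2\xi'(r)\big)-\tfrac12D\beta^2\theta(r).$$

The mean-field transition point $\beta_K$ is the largest $\beta$ for which $\varphi_\beta\le0$ on $[0,1]$. The function $\varphi_{\beta_K}$ has a single positive zero $q_K$ (Lemma 4).

**Theorem.** *Fix an odd $p\ge3$, a dimension $D\ge3$ and $0<\varepsilon<q_K/4$. There are $\Delta,c,C>0$ such that, for every $\zeta\in(0,\Delta)$ and every fixed $M\ge M_0(p,D,\varepsilon,\zeta)$, the following hold as $L\to\infty$.*

*(a) If $\beta\le\beta_K-\zeta$, then $\mathbb P(|q|>\varepsilon)\to0$.*

*(b) If $|\beta-\beta_K|\le\Delta$, then $\mathbb P(|q|>\varepsilon\text{ and }|q-q_K|>\varepsilon)\to0$.*

*(c) If $\beta_K+\zeta\le\beta\le\beta_K+\Delta$, then for large $L$*

$$c(\beta-\beta_K)\le\mathbb P(|q-q_K|\le\varepsilon)\le C(\beta-\beta_K)\le\tfrac12 .$$

*In this range $\chi_{SG}=V\operatorname{Var}q$ is of order $V$, and the link overlap is not self-averaging. The model on $\mathbb Z^D$ almost surely has more than one Gibbs state.*

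*(d) The mean energy per site is Lipschitz in $\beta$, uniformly in $L$.*

Thus a second peak appears within $\zeta$ of $\beta_K$, and by (b) it does not split continuously from the first. Part (d) follows from a known inequality and is included to complete the picture.

**Conventions.** Constants $c,C$ depend only on $p$ and $D$ unless a subscript says otherwise. The parameters of the proof are chosen in the order

$$\rho,\quad\tau,\quad w,\quad w_0,\quad\Delta,\quad\zeta,\quad\eta,\quad M .$$

A term $o(1)$ can be made arbitrarily small, uniformly in $L$, by taking $\Delta$ small and then $M$ large. The choice of $\Delta$ never depends on $\zeta$ or $\eta$. A term $o_M(1)$ requires only large $M$.

Our estimates involve regions with of order $n\ge\eta L$ sites. An estimate holds *safely* if it fails with probability at most $Ce^{-aMn}$, with $a>0$ independent of $M$, $n$ and $L$. For large $M$, we may impose $\exp(C_\eta n\log M)$ such estimates for each $n$, and all of them hold with probability tending to one.

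## III. The method

### Concentration

The law $\mathbb P$ is invariant under the gauge transformations $\sigma\to\omega\sigma$, $J_{e,I}\to\omega_IJ_{e,I}$. We call $Y$ subgaussian with variance $v$ if $\mathbb Ee^{t(Y-\mathbb EY)}\le e^{vt^2/2}$ for all $t$.

The first lemma is not new. The log-concavity behind it is used in [11]. Part (ii) is Pei's concavity in the variances, for which we follow Lemma 6 of the first paper in [9].

**Lemma 1.** *Allow each link its own inverse temperature.*

*(i) A gauge-invariant function of $(J,\sigma)$ that is $a$-Lipschitz in $J$ is subgaussian with variance $a^2$.*

*(ii) Give a set $U$ of links the inverse temperature $t$, and let $m(t)=\mathbb E\sum_{e\in U}X_e(\sigma)$. Then $m(t)=tM\sum_{e\in U}(1-\mathbb EQ_e)$. Moreover $m$ is nondecreasing and $m(t)/t$ is nonincreasing.*

*Proof.* Given one or two replicas, the density of $J$ is a shifted standard Gaussian multiplied by $Z^{-1}$ or $Z^{-2}$, where $Z$ is the partition function. Since $\log Z$ is convex, Gaussian concentration holds for these conditional laws [12]. In (i) the conditional mean does not depend on $\sigma$, by gauge invariance.

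The formula for $m$ is Gaussian integration by parts. Also $m'=\frac12\mathbb EY^2$, with $Y=\sum_U[X_e(\sigma)-X_e(\sigma')]$. The gauge transformation $\omega=\sigma\sigma'$ exchanges the two replicas, so $\mathbb E[Y|\sigma,\sigma']=0$. Hence $0\le m'\le M\sum_U(1-\mathbb EQ_e)=m/t$. ∎

Let $\delta=\delta(\beta)=\mathbb EQ_e$ in the homogeneous model. Lemma 1 shows that $\delta$ and $\beta(1-\delta)$ are nondecreasing, and it proves part (d).

For a set $E$ of links define

$$\ell(E)=\log\Big(2^{-MV}\sum_\sigma\prod_{e\in E}e^{\beta X_e(\sigma)-\beta^2M/2}\Big).$$

We write $E_K$ for the links inside a set $K$ of sites, and $\partial K$ for the links leaving it. The next lemma says that a free energy difference fluctuates only according to the number of links that were changed.

**Lemma 2.** *For disjoint $E$ and $U$, the difference $\ell(E\cup U)-\ell(E)$ is subgaussian with variance $\beta^2M|U|$. If $E\cup U=E_\Lambda$, its mean is at least $-\frac12\beta^2\delta M|U|$.*

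*Proof.* The difference equals $\int_0^\beta(\langle\sum_UX_e\rangle_t-tM|U|)\,dt$, where $U$ has inverse temperature $t$. Each integrand is subgaussian with variance $M|U|$, by Lemma 1(i) and Jensen's inequality. Jensen's inequality in $t$ then gives the first claim. The second follows from $m(t)\ge t\,m(\beta)/\beta$. ∎

### Planting

Define a law $\mathbb P_U$ as follows. Draw the couplings off $U$, and draw $\sigma$ from the Gibbs measure with $U$ removed. Then draw the couplings on $U$ from the Gaussian law tilted by $\prod_Ue^{\beta X_e(\sigma)-\beta^2M/2}$. Under $\mathbb P_U$ these couplings are noisy observations of $\sigma$, and the posterior is $G$. We have

$$d\mathbb P/d\mathbb P_U=\exp\{\ell(E_\Lambda\setminus U)-\ell(E_\Lambda)\}.$$

Lemma 2 therefore gives the following rule.

**Planting rule.** *Suppose $|U|\le Cn$ and $\delta=o(1)$. Then $d\mathbb P/d\mathbb P_U\le e^{o(1)Mn}$ safely. An event of $\mathbb P_U$-probability at most $e^{-aMn}$, with $a$ fixed, is safely avoided under $\mathbb P$. In particular, a $C\sqrt{Mn}$-Lipschitz function of the couplings on $U$ is safely within $o(1)Mn$ of its average over the planted noise.*

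### Replacing a link by fields

A *field of strength $\lambda$* at a site is an observation $\sqrt\lambda\,\sigma_i+g_i$ of each of its spins, with fresh Gaussian noise. It multiplies the weight of $\sigma'$ by $\prod_i\exp[(\lambda\sigma_i+\sqrt\lambda g_i)\sigma_i'-\lambda/2]$. For $r\in[0,1]$ put

$$\lambda(r)=\tfrac12\beta^2\xi'(r),\qquad b(R,r)=\xi(R)-\xi(r)-\xi'(r)(R-r),\qquad\kappa(r)=b(1,r).$$

Note that $\kappa=1-\xi'+\theta$. The next lemma applies the interpolations of [13] to one link at a time. Its errors are uniform in all the data.

**Lemma 3.** *Replace a planted link $e$ by fields of strength $\lambda(r)$ at both of its ends.*

*(i) Fix $\sigma$, and consider a partition sum with arbitrary weights over configurations with $R_e=R$. Then*

$$\mathbb E\log Z_{\rm link}\le\mathbb E\log Z_{\rm fields}+\beta^2M\big[b(R,r)-\tfrac12\theta(r)\big]+o_M(1)M .$$

*(ii) For any prior law of $\sigma$, the conditional entropies satisfy*

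$$H(\sigma|{\rm link})\ge H(\sigma|{\rm fields})-\tfrac12\beta^2M\kappa(r)-o_M(1)M .$$

*Proof.* (i) The planted means contribute constants, whose difference is $\beta^2M[b(R,r)-\theta(r)]+O(1)$. Interpolate the noise from the fields to the link. The derivative is $\frac12\beta^2M[\theta(r)-\mathbb E\langle b(R',r)\rangle]+O(1)$, where $R'$ is the overlap of two replicas on $e$.

We have $b(R',r)\ge0$ for $R'\ge0$. Negative overlaps are handled by Talagrand's positivity principle in its uniform form [14]. For each $a>0$ there is a Gaussian perturbation, with variance bounded in terms of $a$ alone, after which $\{R'\le-a\}$ has mean probability at most $a$, whatever the underlying measure. This perturbation changes the mean logarithms by $O_a(1)$.

(ii) Interpolate the signal-to-noise ratios linearly. The derivative of the entropy is $-\frac12\beta^2M[\kappa(r)-\mathbb E\langle b(R',r)\rangle]+O(1)$.

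As in [15], also reveal $k$ randomly chosen spins of the link, with $k$ uniform on the integers in $[0,\sqrt M]$. This changes the entropies by at most $\sqrt M$. By the chain rule, the mean conditional mutual information between two spins of the link is then $O(M^{-1/2})$. Thus $R'$ concentrates around its thermal average, which is nonnegative. ∎

## IV. Thermodynamic observables

We first collect the mean-field facts. The uniqueness of $q_K$ is known [16], but we include a short proof. The entropy of one spin in a field is $s_1(\lambda)=\log2+\Psi(\lambda)-\lambda/2$. Put

$$S(h)=\max_{0\le r\le1}\Big[s_1\big(h+D\beta_K^2\xi'(r)\big)-\tfrac12D\beta_K^2\kappa(r)\Big],\qquad S(\infty)=0 .$$

**Lemma 4.**

*(i) There is $q_K\in(0,1)$ with $\varphi_{\beta_K}(q_K)=0$ and $-\varphi_{\beta_K}(r)\ge c\min\{r^p,(r-q_K)^2\}$.*

*(ii) For $\beta\le\beta_K-\zeta$ we have $\varphi_\beta(r)\le-c_\zeta\beta^2r^p$. For $\beta_K\le\beta\le2\beta_K$ we have $\max\varphi_\beta\ge c(\beta-\beta_K)$.*

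*(iii) Every $r\in[q_K,1)$ attains $S(h)$ for some finite $h=h(r)$, with $h(q_K)=0$ and $r=\psi(h+D\beta_K^2\xi'(r))$.*

*Proof.* We have $\psi=\mathbb E\tanh^2(\lambda+\sqrt\lambda z)$ and $\psi'=\mathbb E\,{\rm sech}^4(\lambda+\sqrt\lambda z)$. Remove the Gaussian shift and integrate by parts once. This shows that $e(\lambda)=\lambda\psi'/\psi$ is the average of

$$\frac{y}{\sinh y}\cdot\frac{\int_0^y{\rm sech}^3}{\int_0^y{\rm sech}^2}$$

with weight $e^{-y^2/2\lambda}\sinh^2y/\cosh y$ on $y>0$. The displayed function is decreasing. Hence $e(\lambda)$ decreases strictly, from $1$ to $0$.

Positive stationary points of $\varphi_\beta$ have $r=\psi(\lambda)$ and $\lambda/\psi(\lambda)^{p-1}=pD\beta^2$. The left side of the last equation first decreases and then increases, so there are at most two such points. Near zero, $\varphi_\beta\sim-\frac12D\beta^2\theta$. Also $\varphi'_\beta(1)<0$, and $\varphi_\beta(1)>0$ for large $\beta$. Thus at $\beta_K$ the second stationary point is the only positive zero. It satisfies $(p-1)e(\lambda)<1$, which says that $\varphi''_{\beta_K}<0$ there. This proves (i).

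At fixed $\lambda=D\beta^2\xi'(r)$ we have $\varphi_\beta=\Psi(\lambda)-\frac{p-1}{2p}\lambda r$, with $r$ proportional to $\beta^{-2/(p-1)}$. Comparison with $\beta_K$ gives (ii).

For $h>0$, the function maximized in $S(h)$ is $\varphi_{\beta_K}$ plus a strictly increasing function of $r$. Its maximizers therefore lie in $[q_K,1)$. At any stationary point in this interval, the slope of $r\mapsto\psi(h+D\beta_K^2\xi'(r))$ is at most $(p-1)e(\lambda)<1$, where $\lambda$ is the argument of $\psi$. So the maximizer is unique, and hence continuous in $h$. It runs from $q_K$ to $1$, which proves (iii). ∎

We set $h(1)=\infty$. Let $s(h)$ be the conditional entropy per site of $\sigma$ under $\mathbb P$, given $J$ and fields of strength $h$ at all sites. Thus $s=s(0)$ is the thermodynamic entropy.

**Lemma 5.** *For $\beta\le\beta_K+\Delta$ we have $\delta\le C(\beta-\beta_K)_++o_M(1)$. In the range of part (c) we have $\delta\ge c(\beta-\beta_K)$. For $|\beta-\beta_K|\le\Delta$, uniformly in $h$,*

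$$s(h)\le M\,[S(h)+o(1)].\tag{1}$$

*Proof.* Put

$$f=-\frac{\mathbb E\ell(E_\Lambda)}{MV}=D\int_0^\beta t\,\delta(t)\,dt .$$

Let $f_*$ be the mean of $\ell(E_\Lambda)/MV$ when all links are planted. Then

$$f_*=\max\varphi_\beta+o_M(1).\tag{2}$$

For the upper bound, fix the overlaps $R_x$, apply Lemma 3(i) to each link with $r_e=(R_e)_+$, and use the convexity of $\Psi$. Here $b(R_e,r_e)\le0$ because $p$ is odd. Gaussian concentration allows the sum over the $(M+1)^V$ overlap profiles. For the lower bound, apply Lemma 3(ii) with constant $r$, noting that the planted entropy per spin is $\log2-D\beta^2/2+f_*$. The upper-bound argument, with fields $h$ added, also proves (1) for the fully planted model.

If a law has relative entropy $k$ with respect to a Gaussian of unit covariance, the two means of an $a$-Lipschitz function differ by at most $a\sqrt{2k}$ [12]. The planted marginal of $J$ has relative entropy $MVf_*$ with respect to the original one. The $\mathbb P$-law of $J$ given $\sigma$ has relative entropy $MVf$ with respect to the planted one. Therefore

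$$f+f_*\le C\sqrt{f_*},\qquad f+f_*\le C\sqrt f .$$

The first inequality and (2) give $f(\beta_K)=o_M(1)$. The monotonicity of $\delta$ and of $\beta(1-\delta)$ then gives the upper bound on $\delta$.

In the range of (c), the second inequality and Lemma 4(ii) give $f\ge c(\beta-\beta_K)^2$. Since $f(\beta)-f(\beta_K)\le C(\beta-\beta_K)\delta(\beta)$, the lower bound on $\delta$ follows.

Finally, $Vs(h)$ is the mean of a gauge-invariant $C\sqrt{MV}$-Lipschitz function of $J$. It is therefore within $CMV\sqrt f$ of its planted value, which proves (1). ∎

The next estimate has no error proportional to the volume. Let $G_K$ be the Gibbs measure of $K$ with free boundary conditions. The configuration $\sigma$ is still drawn from the whole system.

**Lemma 6.** *For every $K\subset\Lambda$,*

$$\mathbb E[-\log G_K(\sigma_K)]\ge s|K|+\tfrac14\beta^2M(1-\delta)^2|\partial K| .$$

*Proof.* Let $i=I(\sigma;J)/DV$ be the mutual information per link. The marginal law of $\sigma$ is uniform, so $s=M\log2-Di$. The relative entropy of a law with respect to the standard Gaussian is at least half its squared mean. This gives $i\ge\frac12\beta^2M(1-\delta)^2$.

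We now argue as in Shearer's inequality. Since the couplings are independent, $I(\sigma;J_E)\le\sum_{e\in E}I(\sigma;J_e|J_{<e})$ for any ordering of all the links. Averaging the ordering over the lattice symmetries gives $I(\sigma;J_E)\le i|E|$. Hence

$$\mathbb E[-\log G_K(\sigma_K)]\ge H(\sigma_K|J_{E_K})\ge M|K|\log2-i\big(D|K|-\tfrac12|\partial K|\big).\qquad∎$$

## V. The free energy of a droplet

Divide $\Lambda$ into blocks of side $w$, a large power of two. Distances and connectivity of sets refer to the maximum norm.

A union $\Gamma$ of blocks, with $n$ sites in all, is *admissible* if there is a dyadic $d\le L$ such that all its components have diameter at least $d$ and $n\ge\eta V/d^2$. A set $K$ is *admissible of size $n$* if every link of $\partial K$ touches such a $\Gamma$. Since $D\ge3$, we have $n\ge\eta L$.

There are at most $e^{C_\eta n}$ admissible pairs $(\Gamma,K)$ of size $n$. Indeed, the components of $\Gamma$ can be located in at most $(ed^3/\eta)^{n/d}$ ways. Their shapes and $\partial K$ can be chosen in $e^{Cn}$ ways.

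For each link of $\partial K$, put a field of strength $\lambda(q_K)$ at its end in $K$. Define

$$\Phi_K=\mathbb E_g\log\big\langle\text{product of these field factors}\big\rangle_{G_K},$$

where $\mathbb E_g$ averages over the noise of the fields.

**Proposition 7.** *Let $|\beta-\beta_K|\le\Delta$. With probability tending to one, every admissible $K$ of every size $n$ satisfies*

$$\Phi_K\le\tfrac14\beta^2M\theta(q_K)|\partial K|+(Cw^{-2}+o(1))Mn .$$

The first term is the mean-field value. The point is that the error does not contain $|K|$.

### Coarse-graining

The following is a version of the argument of [10]. Fix a dyadic grid. Let $K_l$ be the union of the cubes of side $2^l$ in which $K$ has a strict majority. The last of these sets is $K_*\in\{\emptyset,\Lambda\}$. We have

$$\mathbf 1[x\in K_l\triangle K]\le2^{1-lD}\sum_{|y-x|<2^l}|\mathbf 1_K(x)-\mathbf 1_K(y)| .\tag{3}$$

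The right side does not depend on the grid, and its sum over $x$ is at most $C2^ln$.

**Lemma 8.** *Let $Y(A)$ be centered variables indexed by unions of cubes of side $2^j$. Suppose that $Y(A)-Y(A')$ is subgaussian with variance $v|A\triangle A'|$. For large $L$, with probability at least $1-V^{-3}$, all admissible $K$ satisfy*

$$|Y(K_j)-Y(K_*)|\le C_\eta\sqrt v\,(j+1)2^{-j/2}\,n .$$

*Proof.* Two adjacent cubes with opposite majorities contain at least $c2^{l(D-1)}$ links of $\partial K$. Thus $K_l$ has at most $m=Cn2^{-l(D-1)}$ boundary faces, each next to a cube meeting $\Gamma$. If $m<1$, then $K_l=K_*$.

Otherwise choose a point of $\Gamma$ for each face, and list these points along tours of spanning trees of the components of $\Gamma$. The displacements within components have total length at most $2n$, so their entropy is at most $Cm(l+1)$.

There are $k\le\min(m,n/d)$ starting points, with entropy $k\log(eV/k)$, and $V\le nd^2/\eta$. If $d\le2^{2l(D-1)}$, this entropy is at most $C_\eta m(l+1)$. Otherwise it is at most $(n/d)\log(ed^3/\eta)\le C_\eta m$. Hence $K_l$ has at most $e^{C_\eta m(l+1)}$ possible values.

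A union bound now gives

$$|Y(K_l)-Y(K_{l+1})|\le C_\eta\sqrt{v\,2^ln\,m(l+1)}\le C_\eta\sqrt{v(l+1)}\;2^{-l(D-2)/2}\,n .$$

Since $m(l+1)\ge c\log n$, the failure probability for each $n,d,l$ can be made smaller than $V^{-6}$. Sum over $l\ge j$, using $D\ge3$. ∎

### Proof of Proposition 7

We surround $K$ by fields that become infinite over a distance $w$. Set

$$r_x=q_K+(1-q_K)\min\{1,{\rm dist}(x,K)/w\},\qquad h_x=h(r_x).$$

The set $F=\{x\notin K:h_x<\infty\}$ has at most $Cn$ sites. An infinite field fixes the spins at its site.

Let $N$ be $\mathbb E_g$ of minus the logarithm of the probability of $\sigma$, in the system with all links and the fields $h_x$. Let $N_K$ be the same quantity for $\sigma_K$ in the system that defines $\Phi_K$. Directly from the definitions,

$$\Phi_K=N_K+\log G_K(\sigma_K)+\tfrac14\beta^2M\xi'(q_K)|\partial K| .\tag{4}$$

Put $\Sigma=M\sum_{x\in F}S(h_x)$. We shall prove that, up to errors $(Cw^{-2}+o(1))Mn$,

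$$N\ge N_K+\Sigma-\tfrac14\beta^2M\kappa(q_K)|\partial K|,\tag{5}$$

$$N+\log G_K(\sigma_K)\le\Sigma-\tfrac14\beta^2M|\partial K| .\tag{6}$$

Since $\kappa-1+\xi'=\theta$, the proposition follows from (4)–(6).

**Proof of (5).** Plant the links touching $F$. Condition on the other couplings and on the spins outside $K\cup F$. The prior is then $G_K$ times the uniform law on $F$. Let $\bar N(\sigma_K)$ be the average of $N$ over the planted noise. By gauge invariance it does not depend on the spins outside $K$.

Apply Lemma 3(ii) to each planted link $e=xy$, with $r_e=\min(r_x,r_y)$. The sites of $F$ decouple. At $\beta_K$, the convexity of $s_1$ and Lemma 4(iii) give, for $x\notin K$,

$$s_1\Big(h_x+\sum_{e\ni x}\lambda(r_e)\Big)-\frac{\beta^2}4\sum_{e\ni x}\kappa(r_e)\ge S(h_x)-\frac{\beta^2}4\sum_{e\ni x}b(r_x,r_e).$$

Here $b(r_x,r_e)\le Cw^{-2}$, and only $Cn$ of these terms are nonzero. Passing from $\beta_K$ to $\beta$ costs $o(1)$ per site. So, for *any* prior on $K$, the conditional entropy before the replacement exceeds that of $\sigma_K$ afterwards by at least

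$$A=\Sigma-\tfrac14\beta^2M\kappa(q_K)|\partial K|-(Cw^{-2}+o(1))Mn .$$

Take as prior $G_K$ conditioned on the set $\{\bar N<N_K+A-t\}$, and let $\pi$ be the mass of this set. The first entropy is at most the mean of $\bar N$, since cross-entropy bounds entropy. The second is at least the mean of $N_K$ minus $\log(1/\pi)$, since the mean relative entropy of two posteriors is at most that of their priors. Hence $\pi\le e^{-t}$. The planting rule now shows that (5) holds safely.

**Proof of (6).** We decompose the entropy along a hierarchy of walls. Fix $w_0=2^{k_0}$ and a dyadic grid. All inequalities will be averaged over the $V$ translates of the grid.

For $k_0\le k<\log_2L$, let $\mathcal W_k$ consist of the sites on the lower faces of the cubes of side $2^k$. Put $\mathcal W_{\log_2L}=\emptyset$ and $\mathcal W=\mathcal W_{k_0}$. The *wall of level $k$* is $\mathcal W_{k-1}\setminus\mathcal W_k$. Cut it into pieces by the cubes of side $2^{j(k)}$, where $j(k)=\lceil(1-\frac1{4D})k\rceil$.

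Order $\mathcal W$ by decreasing level, and piece by piece within each level. Put

$$u_x=-\log G(\sigma_x\,|\,\text{earlier wall spins})\ge0 .$$

We call the cubes $\mathcal C$ of side $w_0$ cells. Given the wall spins, the cells are independent. Let $N_{\mathcal C}$ be the analogue of $N$ for the interior of a cell given the wall spins, and let $N^0_{\mathcal C}$ be its value without fields. Define

$$\Theta(K)=\sum_{x\in K\cap\mathcal W}u_x+\sum_{\mathcal C}\frac{|K\cap\mathcal C|}{|\mathcal C|}N^0_{\mathcal C}.$$

Then $\Theta(\Lambda)=-\log G(\sigma)$. The grid average of $\mathbb E\Theta(K)$ is exactly $s|K|$.

Given the spins outside $K\cup F$, the expression $2^{-M|F\cap\mathcal W|}\prod_{x\in K\cap\mathcal W}e^{-u_x}$ is a probability distribution for the remaining wall spins. Its ratio to their true posterior has mean at most one. Therefore

$$N\le\Theta(K)+\sum_{\mathcal C}\Big(N_{\mathcal C}-\frac{|K\cap\mathcal C|}{|\mathcal C|}N^0_{\mathcal C}\Big)+M|F\cap\mathcal W|\log2+t,\qquad\mathbb Ee^t\le1 .\tag{7}$$

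After averaging over grids, the last two terms are safely at most $(C/w_0+o(1))Mn$.

*The sum over cells.* Raise the fields along the path $\max(h_x,y)$, $0\le y<\infty$. This writes $\mathbb EN_{\mathcal C}$ as an integral over $y$ of half the mean posterior variances of the spins at sites with $h_x<y$. Each of these is at most its value in the uniform field $y$, since more observations reduce the mean variance.

Averaging over grids gives $\sum_{\mathcal C}\mathbb EN_{\mathcal C}\le\sum_x\bar s(h_x)$, where $\bar s(h)$ is the conditional entropy of a cell in a uniform field, divided by $|\mathcal C|$. Conditioning reduces entropy, so $\bar s(h)\le s(h)$. The terms with $x\in K$ cancel exactly against the terms $N^0_{\mathcal C}$. By (1), the sum over cells in (7) thus has averaged mean at most $\Sigma+o(1)Mn$.

Only cells meeting $F$ contribute to this sum. By Lemma 1(i) it is safely within $o(1)Mn$ of its mean.

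*The volume terms.* In view of Lemma 6, it remains to compare the centered versions of $\Theta(K)$ and $-\log G_K(\sigma_K)$. They coincide when $K$ is replaced by $K_*$. We show that this replacement changes each of them only slightly.

Up to a constant, $-\log G_K(\sigma_K)$ equals $\ell(E_K)-\beta\sum_{E_K}X_e(\sigma)$. By Lemmas 1 and 2 it satisfies the hypothesis of Lemma 8 with $j=0$ and $v=CM$. The cell part of $\Theta$ does too, since different cells involve disjoint couplings. Both changes are at most $C_\eta\sqrt M\,n$.

On the wall of level $k$ we first replace $K$ by $K_{j(k)}$. Let $\mathcal A$ be the set of wall sites affected, over all levels. A given site belongs to level $k$ for at most a fraction $C2^{-k}$ of the grids. By (3), the grid average of $|\mathcal A|$ is at most

$$Cn\sum_{k>k_0}2^{j(k)-k}\le Cw_0^{-1/(4D)}n .$$

We have $\mathbb Eu_x\le M\log2$ and $\mathbb E\exp\sum_{\mathcal A}u_x\le2^{M|\mathcal A|}$. By Hölder's inequality over the grids, the averaged error is safely at most $(Cw_0^{-1/(4D)}+o(1))Mn$.

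The sum of the $u_x$ over a piece is a difference of two logarithms of partition functions. It depends only on the couplings of its cube of side $2^k$, with Lipschitz constant $C(M2^{kD})^{1/2}$. Such a cube contains at most $2^{k/4}$ pieces, and different cubes involve disjoint couplings. By the Cauchy–Schwarz inequality and Lemma 1(i), Lemma 8 applies to level $k$ with $j=j(k)$ and $v=CM2^{k/2}$. Since $j(k)\ge11k/12$, the changes add up to at most

$$C_\eta\sqrt M\,n\sum_k(k+1)2^{k/4-11k/24}\le C_\eta\sqrt M\,n .$$

These applications of Lemma 8 hold for all grids and levels simultaneously, with probability tending to one. Choosing $w_0\ge w^{8D}$ proves (6). ∎

## VI. The order parameter

### The cost of an overlap profile

Consider a partition $\Lambda=K\cup B\cup O$ with no link between $K$ and $O$. On the links touching $B$ put

$$r_e=q_K\ \text{ on }\partial K,\qquad r_e=0\ \text{ on }\partial O,\qquad r_e=(R_e)_+\ \text{ inside }B .$$

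For $x\in B$ define

$$\lambda_x=\sum_{e\ni x}\lambda(r_e),\qquad\gamma_x=\frac{\beta^2}4\sum_{e\ni x}\theta(r_e)-\Psi(\lambda_x)+\frac12\big(R_x-\psi(\lambda_x)\big)^2 .$$

By convexity of $\Psi$, the first two terms of $\gamma_x$ are together at least the average of $-\varphi_\beta(r_e)$ over $e\ni x$.

**Proposition 9.** *Let $|\beta-\beta_K|\le\Delta$. With probability tending to one, the pair $(\sigma,\sigma')$ satisfies*

$$\sum_{x\in B}\gamma_x\le\beta^2\sum_{e\in\partial K\cup\partial O}b(R_e,r_e)+(Cw^{-2}+o(1))\,n\tag{8}$$

*for every such partition in which $B$ is contained in an admissible set of $n$ sites.*

*If $K=\emptyset$, then (8) holds without the term $Cw^{-2}$ for every $B$ with $n=|B|\ge\eta V$. This last statement also holds for all $\beta\le\beta_K$, with $o_M(1)$ in place of $o(1)$.*

*Proof.* Let $U$ be the set of links touching $B$. Fix the values of $R_x$ on $B$ and of $R_e$ on $U$. The Gibbs probability that $\sigma'$ has these overlaps is

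$$e^{\ell(E_\Lambda\setminus U)-\ell(E_\Lambda)}\Big\langle\mathbf 1_{\rm overlaps}\prod_{e\in U}e^{\beta X_e(\sigma')-\beta^2M/2}\Big\rangle_{G_K\otimes{\rm uniform}\otimes G_O}.$$

Use the planting rule, and apply Lemma 3(i) to each link of $U$. Drop the constraints on $K$ and $O$, which then contribute $\Phi_K$ and $0$.

A site of $B$ contributes at most $M[\Psi(\lambda_x)-\frac12(R_x-\psi(\lambda_x))^2]$. This follows from a Chernoff bound on $R_x$, using $(\log\cosh)''\le1$ and $\psi(\lambda)=\mathbb E\tanh(\lambda+\sqrt\lambda z)$. The logarithm of the Gibbs probability is thus safely at most

$$\Phi_K-\tfrac14\beta^2M\theta(q_K)|\partial K|-M\sum_B\gamma_x+\beta^2M\sum_{\partial K\cup\partial O}b(R_e,r_e)+o(1)Mn .$$

Insert Proposition 7, or $\Phi_\emptyset=0$. There are only $\exp(C_\eta n\log M)$ partitions and profiles of size $n$. After a small increase of the $o(1)$ term, those violating (8) have total probability tending to zero. ∎

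For $\beta\le\beta_K-\zeta$, Lemma 4(ii) and $\psi(\lambda)\le\lambda$ give $\gamma_x\ge c_\zeta R_x^2$. Taking $B=\Lambda$ proves part (a).

### Contours

From now on $|\beta-\beta_K|\le\Delta$. We evaluate $\gamma_x$ at $\beta_K$, which changes it by $o(1)$ and makes it nonnegative.

To classify the sites, use $r_e=(R_e)_+$ on all links. A site is *low* if all its links have $r_e\le q_K/3$. It is *high* if all its links have $r_e\ge2q_K/3$, and *intermediate* otherwise. Low and high sites never share a link. Lemma 4(i) and the strict convexity of $\Psi$ give

$$\gamma_x\ge c\times\begin{cases}R_x^2+\sum_{e\ni x}r_e^p&\text{if }x\text{ is low},\\ (R_x-q_K)^2+\sum_{e\ni x}(r_e-q_K)^2&\text{if }x\text{ is high},\\ 1&\text{if }x\text{ is intermediate}.\end{cases}\tag{9}$$

Take $\tau$ small and $w\ge\tau^{-2}$. A block is *bad* if $\sum\gamma_x\ge\tau w^{D-1}$ in the concentric cube of side $3w$, and *good* otherwise.

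For a good block this cube contains at most $C\tau w^{D-1}$ intermediate sites. By the isoperimetric inequality, all but $C\tau^{D/(D-1)}w^D$ of its sites are of one type, low or high. We give the block that type. Good blocks that touch have the same type.

A *contour* is a component of the set of blocks within two block spacings of a bad block. For dyadic $d\le L/16$, let $\Gamma_d$ be the union of the contours of diameter at least $d$.

We label the blocks outside $\Gamma_d$ as follows. The exterior boundary of a smaller contour is connected [17] and consists of good blocks, so it has a single type. Give each outermost smaller contour, together with its interior, that type. Every other block keeps its own type. Touching blocks outside $\Gamma_d$ then have the same label. Those touching $\Gamma_d$ are good and are labelled by their own type.

**Lemma 10.** *With probability tending to one, $|\Gamma_d|<\eta V/d^2$ for all these $d$.*

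*Proof.* Otherwise $\Gamma_d$ is admissible, with $n=|\Gamma_d|$. For $1\le j\le w-2$, let $K$ be the set of sites within distance $j$ of the blocks labelled high. Define $O$ in the same way from the blocks labelled low, and let $B\subset\Gamma_d$ be the rest.

The links of $\partial K$ lie in good high blocks of $\Gamma_d$, and those of $\partial O$ lie in good low blocks of $\Gamma_d$. No link joins $K$ to $O$.

By (9), a boundary link with an endpoint $x$ of the expected type has $b(R_e,r_e)\le C\gamma_x$. Any other boundary link has $b\le C$. A link is a boundary link for at most one value of $j$. Averaging over $j$, we find a value for which

$$\sum_{\partial K\cup\partial O}b(R_e,r_e)\le\frac Cw\cdot\frac n{w^D}\big(\tau w^{D-1}+\tau^{D/(D-1)}w^D\big)\le C\tau^{D/(D-1)}\frac nw .$$

On the other hand, $\Gamma_d$ contains at least $n/(5w)^D$ bad blocks. Their cubes of side $3w$ lie in $B$ and touch no boundary link, so $\sum_B\gamma_x\ge c\tau n/w$. Inequality (8) would give

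$$c\tau\le C\tau^{D/(D-1)}+C/w+w\,o(1).$$

This is false for our choice of parameters. ∎

On passing from $d$ to $2d$, labels change only on and inside contours of diameter between $d$ and $2d$. These occupy at most $Cd|\Gamma_d|\le C\eta V/d$ sites, and the sum over $d$ is at most $C\eta V$.

At $d=L/16$ the two labels are separated by $O(L^{D-2})$ sites. By isoperimetry, one label covers all but a vanishing fraction of the torus.

Hence, with probability tending to one, good blocks of a single type cover all but $C\eta V$ sites. We call the pair low or high accordingly. By (9), in these two cases

$$\frac1V\sum_x|R_x|\qquad\text{or}\qquad\frac1V\sum_x|R_x-q_K|\tag{10}$$

respectively is at most $C(\tau+\eta)$. Taking $\tau$ and $\eta$ small in terms of $\varepsilon$ proves part (b).

## VII. Sample to sample fluctuations

Let $\beta$ be in the range of part (c). The link overlap $\bar Q=(DV)^{-1}\sum_eQ_e$ has mean $\delta$, which by Lemma 5 is of order $\beta-\beta_K$. This may be much smaller than the error in (10). We must therefore show separately that low pairs cannot account for it.

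**Lemma 11.** *Outside an event of vanishing probability, a low pair has $|\bar Q|\le\delta/2+C\eta$.*

*Proof.* Let $A=\{x:|R_x|>\rho\}$, where $\rho$ is a small constant depending on $p$ and $D$. Let $A'$ be the set of sites of $A$ with a nearest neighbor outside $A$. By (9), for small $\tau$ and large $w$, the set $A$ fills at most half of each good low block. Isoperimetry within these blocks gives

$$|A|\le Cw|A'|+C\eta V .\tag{11}$$

Let $B$ consist of $A$ and its nearest neighbors, and take $K=\emptyset$. Each case of (9) gives $\gamma_x\ge c\rho^2$ on $A'$. There are at most $C|A'|$ links in $\partial O$, and each has $b(R_e,0)\le\rho^p$. If $|B|\ge\eta V$, Proposition 9 gives

$$c\rho^2|A'|\le C\rho^p|A'|+o(1)|A| .$$

Since $p\ge3$, it follows that $|A'|\le o(1)|A|$. By (11), $|A|\le C\eta V$. This also holds trivially if $|B|<\eta V$. Consequently

$$\sum_e|Q_e|\le D\rho\sum_xR_x^2+C\eta V .\tag{12}$$

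By Lemma 2, $\ell(E_\Lambda)\ge-(\frac12D\beta^2\delta+\eta)MV$ with probability tending to one. On this event we may bound the two partition functions from below and average the two Boltzmann factors over $J$. A given overlap profile then has probability at most

$$\exp M\Big[(D\beta^2\delta+2\eta)V+\beta^2\sum_eQ_e-\frac12\sum_xR_x^2\Big].$$

There are $(M+1)^V$ profiles. Thus, with probability tending to one,

$$\frac12\sum_xR_x^2\le\beta^2\sum_eQ_e+(D\beta^2\delta+3\eta)V .$$

Together with (12), this proves the lemma when $16D\beta^2\rho\le1$. ∎

Let $\pi$ be the probability of a high pair. By (10), a high pair has $q_K^p/2\le\bar Q\le1$. Lemma 11 gives, for large $L$,

$$\tfrac12q_K^p\,\pi-\tfrac12\delta-C\eta\le\delta\le\pi+\tfrac12\delta+C\eta .$$

Choose $\eta$ much smaller than $\zeta$. Lemma 5 then gives the two-sided bound in part (c). In particular, $\operatorname{Var}q$ and $\operatorname{Var}\bar Q$ stay bounded away from zero.

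The lack of self-averaging follows from Guerra's identities [18], which here hold at every positive $\beta$. By Lemma 1(i), the energy density of replica 1 has variance $O(1/V)$. Multiply it by $\bar Q_{12}-\delta$ and by $\bar Q_{23}-\delta$, and integrate by parts. Up to $O(V^{-1/2})$, this gives

$$\operatorname{Var}\bar Q_{12}=2\operatorname{Cov}(\bar Q_{12},\bar Q_{13})=3\operatorname{Cov}(\bar Q_{12},\bar Q_{34}).$$

The last covariance is the variance of $\langle\bar Q\rangle$ from sample to sample. It therefore stays positive as $L\to\infty$.

Finally, suppose that the Gibbs state on $\mathbb Z^D$ were almost surely unique. The influence of the boundary of a box on its central spins would then tend to zero in mean as the box grows. For distant $x$ and $y$, the quantity $\langle R_xR_y\rangle$ would be close to a product of functions of disjoint sets of couplings. This would force $\operatorname{Var}q\to0$, a contradiction. Non-uniqueness is a translation-invariant event, so it has probability one. This completes the proof of the theorem. ∎

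## VIII. Discussion

The interactions and the dimension studied in [3], $p=3$ and $D=4$, do support a glass transition of the mean-field kind when the couplings are Gaussian and each site carries enough spins. The same is true in three dimensions. As $M$ grows, the transition temperature and the overlap jump approach their mean-field values. The continuous behavior found at $M=2$ is thus not a general consequence of short-range interactions. No argument that eliminates the discontinuous transition for all finite $M$ can be valid in $D\ge3$.

The other conclusion of [3], that replica symmetry breaks and self-averaging fails in a short-range model without time-reversal symmetry, becomes a theorem at large $M$.

The result has several limits.

- We do not estimate $M_0$, and we do not decide the case $M=2$.
- The Gaussian law enters through Lemma 1, so binary couplings are not covered.
- The glass phase is controlled only in an interval of temperatures below the transition.
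- We resolve the two peaks of $P(q)$ only to a width $\varepsilon$, and their weights only outside a window of width $\zeta$. Both widths can be made arbitrarily small by increasing $M$, but the critical exponents at fixed $M$ remain open.
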